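# Global stability of contact discontinuities in ideal incompressible MHD, and magnetic suppression of the Richtmyer–Meshkov instability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider two ideal incompressible conducting fluids of different densities, separated by a flat interface that is crossed by a uniform magnetic field. We prove that this state is nonlinearly stable for all time. The result holds in every dimension $n\ge2$, for every density ratio and every transversal field direction, with no viscosity, resistivity or surface tension. Smallness is needed only in a scale-invariant norm, and the initial interface may carry a vortex sheet and a current sheet. As a consequence, the Richtmyer–Meshkov growth of a small corrugation saturates, and the final amplitude predicted by linear theory is correct up to a quadratic error.

## 1. The problem and the results

Let $n=d+1\ge 2$, let $\Gamma=\mathbb R^d$ or $\mathbb T^d$, and let $\Omega=\Gamma\times\mathbb R$. Write $x=(x',x_n)$ and $e=(0,\dots,0,1)$. The ideal incompressible MHD equations, with total pressure $p$, are

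$$
\begin{gathered}
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \operatorname{div}u=\operatorname{div}B=0,\\
\partial_t(\rho u)+\sum_j\partial_j(\rho u_ju-B_jB)+\nabla p=0,\qquad
\partial_tB+\sum_j\partial_j(u_jB-B_ju)=0 .
\end{gathered}\tag{1.1}
$$

Fix $\rho_1,\rho_2>0$ and $\beta\in\mathbb R^d$. The planar **contact discontinuity** is the steady state

$$
u=0,\qquad B=\bar B=(\beta,1),\qquad \rho=\rho_1\ \text{ for }x_n<0,\qquad \rho=\rho_2\ \text{ for }x_n>0 .
$$

Any constant field transversal to the interface reduces to this form by rescaling time and, if needed, changing the sign of $B$. We ask whether this state is nonlinearly stable for all time.

### Previous results

*Without an interface.* Global stability of a uniform field at constant density is due to Bardos, Sulem and Sulem [1]. It was extended, uniformly in small dissipation, by He, Xu and Yu [7], Cai and Lei [3], and Wei and Zhang [14]. An extension of [1] to inhomogeneous fluids is attributed to Cai in [9].

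*Contact discontinuities.* The known nonlinear results are local in time and concern the compressible equations. Morando, Trakhinin and Trebeschi [8] treated two dimensions under a Rayleigh–Taylor sign condition. Trakhinin and Wang [11] used surface tension. Wang and Xin [13] removed both assumptions in two and three dimensions.

*Global results with an interface.* For a transversal field, Wang and Xin [12] proved global well-posedness in a periodic slab with resistivity and surface tension. For the ideal equations, Cai and Lei [4] treated current-vortex sheets and Cai [2] the plasma–vacuum interface. Both of these results are two-dimensional, with the field tangent to the interface.

*Richtmyer–Meshkov instability.* Samtaney [10] observed its magnetic suppression numerically. Wheatley, Pullin and Samtaney [15] explained the suppression by solving the linearization of (1.1) for an impulsively accelerated interface.

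To my knowledge, Theorem 1 is the first global stability theorem for multidimensional ideal MHD contact discontinuities. It also appears to be the first for any three-dimensional ideal MHD interface problem with a nonzero magnetic field. Theorem 2 proves the prediction of [15] for the nonlinear equations.

### The data

The initial density $\rho_0$ equals $\rho_1$ below a $C^1$ graph $x_n=h_0(x')$ and $\rho_2$ above it. The fields $u_0,B_0$ are bounded, Lipschitz on each side, and divergence free on $\Omega$ in the sense of distributions. Their tangential components may jump. We assume $(u_0,B_0)\to(0,\bar B)$ uniformly as $|x_n|\to\infty$.

We take $|\nabla h_0|$ and $|B_0-\bar B|$ small enough that each field line crosses the graph once, transversally. Label points by field lines:

$$
\partial_zX^0=B_0(X^0),\qquad X^0(y,0)=(y,h_0(y)),\qquad (y,z)\in\Gamma\times\mathbb R .
$$

Put $G=(U,b)=(u_0,B_0-\bar B)\circ X^0$. Write $f(y)=\int\hat f(\xi)e^{i\xi\cdot y}d\xi$, where $d\xi$ is counting measure if $\Gamma=\mathbb T^d$. We assume that $\hat G(\xi,\cdot)$ is absolutely continuous on each half-line, with derivative $\hat G'$, and set

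$$
\Theta(\xi)=|\widehat{\nabla h_0}|+\|\hat G\|_{L^\infty_z}+|\xi|\,\|\hat G\|_{L^1_z}+\|\hat G'\|_{L^1_z},
\qquad \varepsilon=\int\Theta\,d\xi .
$$

For $\Gamma=\mathbb R^d$, $\varepsilon$ is invariant under the dilations of $(t,x)$ that preserve (1.1). We also assume, for some integer $s\ge0$ and with no smallness, that

$$
\int(1+|\xi|)^s\Big((1+|\xi|)\Theta+\|\hat G'\|_{L^\infty_z}\Big)d\xi<\infty. \tag{1.2}
$$

Section 8 gives a simple pointwise sufficient condition for these hypotheses.

**Theorem 1.** There are $\varepsilon_*,C>0$, depending only on $n,\rho_1,\rho_2,\beta$, with the following property. If $\varepsilon\le\varepsilon_*$ and (1.2) holds, then (1.1) has a global distributional solution with these data. It is given by bi-Lipschitz maps $X(t,\cdot)$ of $\Omega$ through

$$X(0)=X^0,\qquad u\circ X=\partial_tX,\qquad B\circ X=\partial_zX,$$

and it has the following properties.

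**(a) Stability.** The density equals $\rho_1$ below and $\rho_2$ above the surface $X(t,\Gamma,0)$. This surface is a graph $x_n=h(t,x')$, and

$$
\sup_{t\ge0}\|(u,\,B-\bar B,\,\nabla h)(t)\|_{L^\infty}+\int_0^\infty\|\nabla p(t)\|_{L^\infty}dt\le C\varepsilon .
$$

**(b) Regularity.** The slope $\nabla h(t)$ is bounded in $C^{s+1}$, uniformly in $t$. The two Alfvén fronts, which are the images of $z=t/\sqrt{\rho_2}$ and $z=-t/\sqrt{\rho_1}$, divide space-time into three regions. On each region $u$ and $B$ are Lipschitz. In particular, they are continuous across the density interface for $t>0$. If $u_0,B_0$ are continuous, then $u,B$ are Lipschitz on all of $[0,\infty)\times\Omega$.

**(c) Relaxation.** We have

$$\int_0^\infty\|\partial_t\nabla_yX(t,\cdot,0)\|_{L^\infty}dt\le C\varepsilon .$$

Hence the interface converges in $C^1_{\rm loc}$, up to translations, to a limiting graph. Moreover $(u,B)\circ X\to(0,\bar B)$ as $t\to\infty$, uniformly on each strip $|z|\le R$.

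**(d) Uniqueness.** The solution is unique in the class defined in Section 6, Step 5. That class imposes no smallness.

Every graph is a steady state when $u=0$ and $B=\bar B$, so the limit in (c) need not be flat.

The impulsive model of the Richtmyer–Meshkov problem gives fluid at rest the velocity $Ve$ at infinity by a pressure impulse. In the moving frame, the data satisfy

$$
B_0=e,\qquad \operatorname{div}u_0=0,\qquad \rho_0(u_0+Ve)\ \text{is a gradient},\qquad u_0\to0\ \text{ as }|x_n|\to\infty. \tag{1.3}
$$

**Theorem 2.** Let $\beta=0$ and $V\in\mathbb R$. Suppose that $\int|\xi||\widehat{\nabla h_0}|\,d\xi<\infty$ and that $\varepsilon_h=\int|\widehat{\nabla h_0}|\,d\xi$ is small, depending on $n,\rho_1,\rho_2,V$. Then (1.3) has a solution to which Theorem 1 applies, and in $L^\infty(\Gamma)$

$$
\lim_{t\to\infty}\nabla_yX_n(t,\cdot,0)=\Big(1+V\big(\sqrt{\rho_2}-\sqrt{\rho_1}\big)\Big)\nabla h_0+O(\varepsilon_h^2).
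$$

On $\mathbb T^d$, the crest-to-trough height of the interface therefore converges to $|1+V(\sqrt{\rho_2}-\sqrt{\rho_1})|\operatorname{osc}h_0+O(\varepsilon_h^2)$.

### The method

We start from the key idea of Cai and Lei [3], which has its roots in [1]. Each nonlinear interaction, including the pressure, pairs two Alfvén waves $\Lambda^+$ and $\Lambda^-$ that travel in opposite directions. Such products are integrable in time although neither wave decays. In [3] this is captured by moving weights and Alinhac's ghost weight. We use a scale-invariant form of the same mechanism, estimate (3.2).

A density jump breaks this structure at the linear level. It reflects one wave into the other, and it creates a pressure that is linear in the acceleration of the interface. Neither effect is small. The new step is Lemma 4: the normal velocity and normal field on the interface solve a $2\times2$ system that is damped at a rate comparable to $|\xi|$, for all $\rho_1,\rho_2,\beta$. The acceleration is therefore integrable in time with no loss of derivatives, and one contraction argument gives the global solution.

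We write the equations as a wave equation along field lines, coupled to a div–curl system for the pressure force. At constant density, this formulation and the propagation of the Jacobian by a wave equation appear in the local theory of Giardi [6], who builds on work of Zhang. The use of the Wiener algebra is familiar from the Muskat problem [5].

## 2. Lagrangian formulation

From now on $\rho=\rho(z)$ equals $\rho_1$ for $z<0$ and $\rho_2$ for $z>0$. Put

$$
r=\sqrt\rho,\qquad \zeta=rz,\qquad L^\pm=r\partial_t\pm\partial_z,\qquad \Box=\rho\,\partial_t^2-\partial_z^2 .
$$

Away from $z=0$ we have $L^\pm=r(\partial_t\pm\partial_\zeta)$ and $\Box=L^+L^-$. Write

$$
X=(y+\beta z,z)+Y,\qquad \Lambda^\pm=L^\pm Y,\qquad D=(\nabla_y,\ \partial_z-\beta\cdot\nabla_y).
$$

Then $DX=I+DY$, and the initial displacement is $Y^0=h_0e+\int_0^zb\,dz'$. In the variables $(y,z)$ we set $\operatorname{div}W=D\cdot W$ and $(\operatorname{curl}W)_{ij}=D_iW_j-D_jW_i$.

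Define $N$ by $N\cdot w=\det(\partial_{y_1}X,\dots,\partial_{y_d}X,w)$. It is a polynomial in $\nabla_yY$ with constant term $e$. The Jacobian of $X$ is $\Phi=N\cdot X_z$. By Liouville's theorem and the continuity of the normal component of $B_0$, the Jacobian of $X^0$ is a function $J(y)$ of $y$ alone.

We look for $Y$ and $P$ such that

$$\Box Y=-P,\qquad Y(0)=Y^0,\qquad Y_t(0)=U, \tag{2.1}$$

$$\Phi=J(y),\qquad P+(DY)^TP=Dq\ \text{ for some function }q\text{ on }\Omega. \tag{2.2}$$

Suppose that $Y$ is Lipschitz, $\|DY\|_\infty\le\frac12$, and $P$ is bounded. Then (2.1)–(2.2) imply (1.1), as follows. The map $X(t,\cdot)$ is bi-Lipschitz. Define the Eulerian $\rho,u,B,p$ by composing $\rho(z),X_t,X_z,q$ with $X^{-1}$, so that $P=(\nabla p)\circ X$. For a bounded $f$ and a test function $\varphi$,

$$
\int (f\circ X^{-1})(\varphi_t+u\cdot\nabla\varphi)\,dx=\int f\,\partial_t(\varphi\circ X)\,J\,dy\,dz,
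$$

$$
\int (f\circ X^{-1})\,B\cdot\nabla\varphi\,dx=\int f\,\partial_z(\varphi\circ X)\,J\,dy\,dz .
$$

Since $J$ is independent of $t$ and $z$, the five identities

$$
\partial_t\rho=0,\quad \partial_t1=0,\quad\partial_z1=0,\quad \partial_t(\rho X_t)-\partial_zX_z=-P,\quad \partial_tX_z=\partial_zX_t
$$

become the five equations in (1.1).

We shall use the following elementary fact.

**(U)** If $\Psi\in L^\infty_{\rm loc}(\mathbb R^2_{t,z})$ vanishes for $t<0$ and $\Box\Psi=0$, then $\Psi=0$.

To prove it, mollify in $t$. The equation then makes $\Psi$ locally $W^{2,\infty}$, and the energy inequality on backward characteristic triangles applies.

## 3. Norms and products

For $c=-1,0,1$, let $\gamma_c$ be the ray $\{\zeta=ct,\ t>0\}$. These rays cut the half-plane $t>0$ into four sectors. Let $\delta_c$ denote, at each time, the unit mass in $z$ located on $\gamma_c$. Let $[f]_c$ be the jump across $\gamma_c$, upper value minus lower value, and write $[f]=[f]_0$. In the norms below, functions of $(t,z)$ are extended by zero to $t<0$.

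Fix a parameter $\lambda\ge0$. For each frequency $\xi$, put $k=|\xi|$ and $\ell=1+\lambda k$. **All implicit constants are independent of $\xi$, $\lambda$ and $s$.** The choice $\lambda=0$ gives scale-invariant norms, while $\lambda>0$ also gives Lipschitz bounds.

For functions of one variable, set

$$
\|\phi\|_Z=\ell\|\phi\|_{L^1}+\lambda\|\phi\|_{L^\infty},\qquad
\|f\|_{\mathcal D}=\ell\big(\|f\|_{L^\infty}+k\|f\|_{L^1}+\|f'\|_{L^1}\big)+\lambda\|f'\|_{L^\infty}.
$$

In $\mathcal D$ the function may jump at $z=0$, and $f'$ is its derivative on the two half-lines.

For functions and measures in $(t,z)$ we use four kinds of space.

- **Coefficients.** $\mathcal C$ consists of bounded functions that extend continuously to each closed sector, with $\|f\|_{\mathcal C}=\ell\sup|f|$.

- **Travelling waves.** $\|f\|_{\mathcal E^\pm}=\inf\{\|\phi\|_Z:\ |f(t,z)|\le\phi(t\pm\zeta)\text{ a.e.}\}$.

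- **Sources.** $\mathcal S$ consists of measures $g=g^{\rm ac}(t,z)+\sum_cg^c(t)\delta_c$, with
$$
\|g\|_{\mathcal S}=\sum_{c=-1}^1\big(\|I_cg^{\rm ac}\|_Z+\|g^c\|_Z\big),\qquad I_cf(t)=\int_{\mathbb R}|f(t-c\zeta,z)|\,d\zeta .
$$

- **Forces.** $\|f\|_{\mathcal P}=\big\|\,\|f(t,\cdot)\|_{L^\infty_z}\big\|_Z+\|kf\|_{\mathcal S}+\|\partial_zf\|_{\mathcal S}$. Here $\partial_z$ is the distributional derivative, so $f$ may jump across the three rays.

For each of these Banach spaces $\mathcal B$, and $f$ depending also on $y$, define

$$\|f\|_{A\mathcal B}=\int\ell^s\|\hat f(\xi)\|_{\mathcal B}\,d\xi .$$

**Lemma 1 (products).** For $\mathcal B=\mathcal C,\mathcal E^\pm,\mathcal S$,

$$\|fg\|_{A\mathcal B}\le\|f\|_{A\mathcal C}\|g\|_{A\mathcal B}, \tag{3.1}$$

where a mass on a ray may be multiplied by either one-sided trace of $f$. Moreover,

$$\|fg\|_{A\mathcal S}\lesssim\|f\|_{A\mathcal E^+}\|g\|_{A\mathcal E^-}. \tag{3.2}$$

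If $f\in A\mathcal C$ is continuous across $\gamma_{\pm1}$, then

$$\|f\delta_{\pm1}\|_{A\mathcal S}\le\|f\|_{A\mathcal E^\pm}. \tag{3.3}$$

*Proof.* Products are convolutions in $\xi$, and $\ell(\xi_1+\xi_2)\le\ell(\xi_1)\ell(\xi_2)$. It therefore suffices to consider two fixed frequencies, and (3.1) is immediate.

If $|f|\le\phi(t+\zeta)$ and $|g|\le\psi(t-\zeta)$, then

$$
I_1(fg)\le\tfrac12\|\psi\|_{L^1}\phi,\qquad I_{-1}(fg)\le\tfrac12\|\phi\|_{L^1}\psi,\qquad I_0(fg)(t)\le(\phi*\psi)(2t).
$$

This gives (3.2).

For (3.3), the bound $|f|\le\phi(t\pm\zeta)$ holds a.e. on almost every line $t\pm\zeta=\text{const}$. By continuity, $|f|\le\phi(2t)$ a.e. on $\gamma_{\pm1}$. ∎

## 4. Three linear estimates

In this section $\xi$ is fixed. With $\theta=\beta\cdot\xi$, we have $D=(i\xi,\partial_z-i\theta)$. Define the vector kernel

$$
K(z)=\tfrac12e^{i\theta z-k|z|}\,(-i\xi/k,\ \operatorname{sgn}z),
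$$

where $\xi/k$ means $0$ if $\xi=0$. Then $\operatorname{div}K=\delta_0$ and $\operatorname{curl}K=0$. With $*$ denoting convolution in $z$, set

$$
\mathcal H(\mu,\omega)_j=K_j*\mu+\sum_iK_i*\omega_{ij}.
$$

**Lemma 2 (div–curl system).** We have $\|K_j*g\|_{\mathcal P}\lesssim\|g\|_{\mathcal S}$.

Suppose that $\mu$ and $\omega$ are finite measures on $\mathbb R$, with $\omega=\operatorname{curl}R$ for some bounded $R$. Then $W=\mathcal H(\mu,\omega)$ solves $\operatorname{div}W=\mu$, $\operatorname{curl}W=\omega$. For $\xi\ne0$ it is the only bounded solution. For $\xi=0$ it is the only solution with $W(+\infty)=-W(-\infty)$.

*Proof.* Let $M(t)$ be the total variation of $g(t,\cdot)$. Then $\|M\|_Z\lesssim\|g\|_{\mathcal S}$ and $|K_j*g|\le M$.

The function $w=ke^{-k|z|}*|g|$ satisfies $\int w\,dz\le2M(t)$ and $w\le kM(t)$. The first inequality gives $\|I_0w\|_Z\lesssim\|M\|_Z$ and $\|I_{\pm1}w\|_{L^1}\lesssim\|M\|_{L^1}$. The second gives $\|I_{\pm1}w\|_{L^\infty}\le k\|M\|_{L^1}$. Since $\lambda k\le\ell$, we obtain $\|w\|_{\mathcal S}\lesssim\|g\|_{\mathcal S}$. The estimate now follows from

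$$k|K_j|+|\partial_zK_j|\lesssim ke^{-k|z|}+\delta_0 .$$

For $\xi\neq0$ we have $K=DE$, where $E=-e^{i\theta z-k|z|}/(2k)$ is the fundamental solution of $D\cdot D$. Hence $W=R+D\big(E*(\mu-\operatorname{div}R)\big)$, which solves the system. A bounded solution of the homogeneous system satisfies $(\partial_z-i\theta)^2W=k^2W$, and so it vanishes.

For $\xi=0$ the system simply prescribes $\partial_zW$, and $K=\frac12(\operatorname{sgn}z)\,e$. ∎

Next consider the scalar problem

$$\Box\eta=-f,\qquad \eta(0)=\eta^0,\qquad\eta_t(0)=\eta^1, \tag{4.1}$$

with $f\in\mathcal P$, and put

$$\mathsf d=\ell k|\eta^0(0)|+\|\partial_z\eta^0\|_{\mathcal D}+\|\eta^1\|_{\mathcal D}.$$

Write $w^\pm=L^\pm\eta$, $v(t)=\eta_t(t,0)$ and $m(t)=\eta_z(t,0)$.

**Lemma 3 (waves on a field line).** Problem (4.1) has a unique Lipschitz solution. The functions $\eta_t,\eta_z$ are continuous across $\gamma_0$, and $w^\pm$ is continuous across $\gamma_{\pm1}$. With $\partial_zw^\pm$ taken inside the sectors,

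$$
\|(k\eta,\eta_t,\eta_z)\|_{\mathcal C}+\sum_\pm\|(kw^\pm,\partial_zw^\pm)\|_{\mathcal E^\pm}+\|(kv,km,v',m')\|_Z\lesssim \mathsf d+\|f\|_{\mathcal P}.
$$

If $\partial_z\eta^0$ and $\eta^1$ are continuous and $[f]_{\pm1}=0$, then $\eta\in C^1$.

*Proof.* Use the coordinates $(t,\zeta)$ and put $F=f/r$. On each side of $\gamma_0$ the equation is $(\partial_t\mp\partial_\zeta)w^\pm=-F$.

The incoming waves are $w^+$ in $\zeta>0$ and $w^-$ in $\zeta<0$. For $\zeta\ge0$,

$$
w^+(t,\zeta)=w^+(0,t+\zeta)-\int_0^tF(\tau,t+\zeta-\tau)\,d\tau, \tag{4.2}
$$

and the formula for $\zeta\le0$ is symmetric. Let $\alpha_2=w^+(\cdot,0+)$ and $\alpha_1=w^-(\cdot,0-)$. Across $\gamma_0$, equation (4.1) requires $[\eta_t]=[\eta_z]=0$. Thus $v$ and $m$ are determined by

$$r_2v+m=\alpha_2,\qquad r_1v-m=\alpha_1. \tag{4.3}$$

The outgoing wave in $\zeta>0$ is then

$$
w^-(t,\zeta)=-\int_{(t-\zeta)_+}^tF(\tau,\tau+\zeta-t)\,d\tau+
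\begin{cases}w^-(0,\zeta-t),&\zeta>t,\\ (r_2v-m)(t-\zeta),&\zeta<t,\end{cases} \tag{4.4}
$$

and again the other side is symmetric. These formulas construct the solution, and (U) gives uniqueness. The continuity statements and the bound for $\eta_t,\eta_z$ in $\mathcal C$ follow by dominated convergence, since $\|f(t,\cdot)\|_{L^\infty}$ is integrable in $t$.

Differentiating (4.2) gives, a.e.,

$$
\partial_\zeta w^+=(\partial_\zeta w^+)(0,t+\zeta)-\int_0^t(\partial_\zeta F)^{\rm ac}(\tau,t+\zeta-\tau)\,d\tau-\tfrac12\mathbf 1_{\zeta<t}\,[F]_1\Big(\frac{t+\zeta}2\Big).
$$

Each term here, and each term of (4.2) multiplied by $k$, is bounded by a function of $t+\zeta$ whose $Z$ norm is $\lesssim\mathsf d+\|f\|_{\mathcal P}$. For the integrals this uses $I_1$.

The derivative $\alpha_2'$ equals the last display at $\zeta=0$, minus $F(t,0+)$. So $k\alpha_2$ and $\alpha_2'$ are bounded in $Z$, and likewise $k\alpha_1$ and $\alpha_1'$. By (4.3), so are $kv,km,v',m'$.

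Now differentiate (4.4) in $\zeta$ inside a sector. The path of integration crosses no ray. We obtain an integral bounded by $I_{-1}\big((\partial_\zeta F)^{\rm ac}\big)(t-\zeta)$, a derivative of the data or of $r_2v-m$, and, when $\zeta<t$, the endpoint term $-F(t-\zeta,0+)$. All are bounded in $\mathcal E^-$. The same holds for each term of $kw^-$.

Finally, $2r\eta_t=w^++w^-$, so

$$
k|\eta(t,z)|\le k|\eta^0(0)|+k\|\partial_z\eta^0\|_{L^1}+C\int_0^\infty\big(k|w^+|+k|w^-|\big)(\tau,z)\,d\tau .
$$

The $\mathcal E^\pm$ bounds control $\ell$ times the last integral. ∎

The next lemma handles the pressure created by the acceleration of the interface.

**Lemma 4 (damping at the interface).** Given the data and $f\in\mathcal P$, there is a unique $\sigma\in Z$ such that the solution of (4.1), with $f$ replaced by $f+\sigma(t)K_n(z)$, satisfies

$$\sigma=-[\rho]\,v'.$$

It depends linearly on $(\eta^0,\eta^1,f)$, and $\|\sigma\|_Z\lesssim\mathsf d+\|f\|_{\mathcal P}$. Uniqueness also holds on each interval $[0,T]$, and $\sigma|_{[0,T]}$ depends only on the data and $f|_{[0,T]}$.

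*Proof.* First let $\sigma\in Z$ be arbitrary. By Lemma 2, $\sigma K_n\in\mathcal P$. Put $\kappa=k-i\theta$, so that

$$K_n=\tfrac12e^{-\kappa z}\quad(z>0),\qquad K_n=-\tfrac12e^{-\bar\kappa|z|}\quad(z<0).$$

Let $\alpha_1^0,\alpha_2^0$ be the incoming traces when $\sigma=0$. By (4.2),

$$
\alpha_2=\alpha_2^0-\frac1{2r_2}\int_0^te^{-\kappa(t-\tau)/r_2}\sigma(\tau)\,d\tau,\qquad
\alpha_1=\alpha_1^0+\frac1{2r_1}\int_0^te^{-\bar\kappa(t-\tau)/r_1}\sigma(\tau)\,d\tau .
$$

Set $g_2=(r_2\partial_t+\kappa)\alpha_2^0$ and $g_1=(r_1\partial_t+\bar\kappa)\alpha_1^0$. Lemma 3 gives $\|g_j\|_Z\lesssim\mathsf d+\|f\|_{\mathcal P}$. By (4.3),

$$
(r_2\partial_t+\kappa)(r_2v+m)=g_2-\tfrac\sigma2,\qquad (r_1\partial_t+\bar\kappa)(r_1v-m)=g_1+\tfrac\sigma2. \tag{4.5}
$$

The initial value $(v,m)(0)$ is fixed by the data through (4.3), and $\ell|(v,m)(0)|\lesssim\mathsf d$.

Now impose $\sigma=-(\rho_2-\rho_1)v'$. With $\rho_*=(\rho_1+\rho_2)/2$, the equations become

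$$
\begin{aligned}
\rho_*v'+r_2m'+\kappa(r_2v+m)&=g_2,\\
\rho_*v'-r_1m'+\bar\kappa(r_1v-m)&=g_1 .
\end{aligned}\tag{4.6}
$$

Put $\chi=r_2\kappa-r_1\bar\kappa$. Since $\kappa+\bar\kappa=2k$, system (4.6) is equivalent to

$$
\begin{aligned}
(r_1+r_2)\rho_*v'+2kr_1r_2\,v-\bar\chi\,m&=r_1g_2+r_2g_1,\\
(r_1+r_2)\,m'+\chi\,v+2k\,m&=g_2-g_1 .
\end{aligned}
$$

The coupling between $v$ and $m$ is skew-Hermitian. Hence, when $g_1=g_2=0$,

$$
\frac{r_1+r_2}2\,\frac d{dt}\big(\rho_*|v|^2+|m|^2\big)+2k\big(r_1r_2|v|^2+|m|^2\big)=0 .
$$

The propagator is therefore $O(e^{-c_0kt})$ for some $c_0>0$, and its generator is $O(k)$. Writing $g=(g_1,g_2)$, Duhamel's formula gives

$$
|v'(t)|\lesssim|g(t)|+ke^{-c_0kt}|(v,m)(0)|+\int_0^tke^{-c_0k(t-\tau)}|g(\tau)|\,d\tau .
$$

Thus $\|v'\|_Z\lesssim\|g\|_Z+\ell|(v,m)(0)|$. This includes the case $k=0$. We have proved uniqueness and the estimate.

For existence, solve (4.6) and define $\sigma=-[\rho]v'$. The traces of the resulting $\eta$ solve (4.5) with the same right-hand side and initial value as $(v,m)$. They therefore equal $(v,m)$. Every step runs forward in time, which gives the last assertion. ∎

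## 5. The nonlinear terms

Set

$$\varepsilon_\lambda=\int\ell^s\big(\ell\,\Theta+\lambda\|\hat G'\|_{L^\infty}\big)d\xi,\qquad \|P\|=\|P\|_{A\mathcal P}.$$

For $P\in A\mathcal P$, let $Y$ solve (2.1), and let $a=\partial_t^2Y(t,y,0)$ be the acceleration of the interface. Only derivatives of $Y$ are summed over $\xi$, and $Y$ itself is $Y^0+\int_0^tY_t$. With $\nabla=\nabla_{y,z}$ taken inside the sectors, Lemma 3 gives

$$
\|(Y_t,\nabla Y)\|_{A\mathcal C}+\sum_\pm\|\nabla\Lambda^\pm\|_{A\mathcal E^\pm}+\|(a,\nabla_yY_t|_{z=0})\|_{AZ}\lesssim\varepsilon_\lambda+\|P\|. \tag{5.1}
$$

Let $N'$ and $N''$ be the first and second differentials of the polynomial $N$, evaluated at $\nabla_yY$. Let $N'_0$ be the first differential at $0$. Define

$$\omega_{ij}(P)=D_iY\cdot D_jP-D_jY\cdot D_iP,$$

$$
\begin{aligned}
\mu(P)={}&(e-N)\cdot\big(\partial_zP+[\rho]a\,\delta_0\big)+\bar B\cdot N_0'\nabla_yP-X_z\cdot N'\nabla_yP\\
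&+X_z\cdot N''(\nabla_y\Lambda^+,\nabla_y\Lambda^-)
+\sum_\pm\big(N'\nabla_y\Lambda^\pm\big)\cdot\Big((\partial_z\Lambda^\mp)^{\rm ac}+[\Lambda^\mp]_{\pm1}\,\delta_{\pm1}\Big).
\end{aligned}
$$

These products are unambiguous. The measure $\partial_zP$ is multiplied only by polynomials in the continuous function $\nabla_yY$, and $\nabla_y\Lambda^\pm$ is continuous across $\gamma_{\pm1}$.

**Lemma 5.** Let $\lambda\ge0$ and $\varepsilon_\lambda,\|P\|,\|\tilde P\|\le1$. Then

$$
\begin{aligned}
\|(\mu,\omega)(P)\|_{A\mathcal S}&\lesssim(\varepsilon_\lambda+\|P\|)^2,\\
\|(\mu,\omega)(P)-(\mu,\omega)(\tilde P)\|_{A\mathcal S}&\lesssim(\varepsilon_\lambda+\|P\|+\|\tilde P\|)\,\|P-\tilde P\| .
\end{aligned}
$$

*Proof.* The terms of $\omega$ and of the first line of $\mu$ are products of two factors. One is a polynomial in $\nabla Y$ without constant term. The other is a first derivative of $P$, or $a\delta_0$. These terms are bounded by (3.1) and (5.1).

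In the second line of $\mu$, each absolutely continuous term contains one factor $\nabla\Lambda^+$ and one factor $\nabla\Lambda^-$. This is the null structure, and (3.1)–(3.2) apply. The terms carried by $\gamma_{\pm1}$ are bounded by (3.3) and (3.1).

All terms are multilinear of degree at least two. The difference $Y-\tilde Y$ solves (2.1) with zero data and force $P-\tilde P$, so the second estimate follows in the same way. ∎

**Lemma 6.** Let $\lambda>0$, $\varepsilon_\lambda<\infty$ and $P\in A\mathcal P$. Then, in distributions on $t>0$,

$$\omega(P)=-\operatorname{curl}\big((DY)^TP\big), \tag{5.2}$$

$$\Box\Phi=\mu(P)-\operatorname{div}P-[\rho]a_n\delta_0. \tag{5.3}$$

*Proof.* Identity (5.2) holds for smooth $Y$, because the second derivatives of $Y$ cancel. In general, mollify $Y$ in $(y,z)$. Then $\nabla_yY$ converges locally uniformly and $Y_z$ converges boundedly a.e. Since $\nabla_yP$ is a locally integrable function, we can pass to the limit.

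For (5.3), fix $y$. Because $\lambda>0$, estimate (5.1) shows that $\nabla_yY$ is Lipschitz in $(t,z)$. It also shows that $Y_z$ is Lipschitz on each of the three regions separated by $\gamma_{\pm1}$. Differentiate (2.1), using $\partial_z(\rho Y)=\rho Y_z+[\rho]Y\delta_0$:

$$\Box\nabla_yY=-\nabla_yP,\qquad \Box Y_z=-\partial_zP-[\rho]a\,\delta_0. \tag{5.4}$$

If $f,g$ are Lipschitz and $\Box f,\Box g$ are measures, then

$$\Box(fg)=f\,\Box g+g\,\Box f+L^+f\,L^-g+L^-f\,L^+g. \tag{5.5}$$

Indeed, $(\rho g_t,-g_z)$ is a bounded vector field whose divergence in $(t,z)$ is a measure. The Leibniz rule for its product with $f$ follows by mollifying $f$. Exchanging $f$ and $g$ and adding gives (5.5). Repeated use of (5.5) yields

$$\Box N=-N'\nabla_yP+N''(\nabla_y\Lambda^+,\nabla_y\Lambda^-),\qquad L^\pm N=N'\nabla_y\Lambda^\pm. \tag{5.6}$$

Rule (5.5) applies to $\Phi=N\cdot X_z$ away from $\gamma_{\pm1}$. We check that it also holds near $\gamma_1$. There $L^+$ is tangent to the ray, so

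$$L^+\Phi=L^+N\cdot X_z+N\cdot L^+Y_z,$$

with all factors bounded. By (5.4) and (5.6), along almost every integral line of $L^-$ the functions $N$ and $L^+N$ are absolutely continuous, while $X_z$ and $L^+Y_z$ have bounded variation. The one-dimensional Leibniz rule along these lines gives (5.5). The ray $\gamma_{-1}$ is symmetric.

Now insert (5.4) and (5.6) into (5.5), together with

$$L^\mp Y_z=(\partial_z\Lambda^\mp)^{\rm ac}+[\Lambda^\mp]_{\pm1}\delta_{\pm1}.$$

Expanding the determinant gives

$$\bar B\cdot N_0'\nabla_yP=\sum_{j\le d}\big(\partial_{y_j}P_j-\beta_j\partial_{y_j}P_n\big)=\operatorname{div}P-\partial_zP_n .$$

Identity (5.3) follows. ∎

## 6. Proof of Theorem 1

**Step 1: the fixed point.** Define

$$\mathcal T(P)=\mathcal H\big(\mu(P),\omega(P)\big)+\sigma K .$$

Here, at each frequency, $\sigma$ is given by Lemma 4 with $f=\mathcal H(\mu,\omega)_n$ and data $(\hat Y^0_n,\hat U_n)$. The map $\mathcal T$ preserves real-valued functions. By Lemmas 2, 4 and 5,

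$$
\|\mathcal T(0)\|\lesssim\varepsilon_\lambda,\qquad
\|\mathcal T(P)-\mathcal T(\tilde P)\|\lesssim(\varepsilon_\lambda+\|P\|+\|\tilde P\|)\,\|P-\tilde P\| .
$$

Choose a small $R_0$, and then a smaller $\varepsilon_*$, both independent of $\lambda$ and $s$. Whenever $\varepsilon_\lambda\le2\varepsilon_*$, the map $\mathcal T$ is then a $\frac12$-contraction from the ball of radius $R_0$ into the ball of radius $R_0/2$.

By (1.2) and dominated convergence, we can fix $\lambda>0$ with $\varepsilon_\lambda\le2\varepsilon$. We obtain a fixed point $P$ with $\|P\|\lesssim\varepsilon$. By (5.1), we may assume $\|DY\|_\infty\le\frac12$.

At the fixed point, $\hat Y_n$ is the solution described in Lemma 4, so $\sigma=-[\rho]a_n$. Lemma 2 applies because of (5.2), and gives

$$\operatorname{curl}P=\omega(P),\qquad \operatorname{div}P=\mu(P)-[\rho]a_n\delta_0 .$$

By Lemma 6,

$$\operatorname{curl}\big(P+(DY)^TP\big)=0,\qquad \Box\Phi=0\quad\text{for }t>0. \tag{6.1}$$

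**Step 2: the Jacobian.** Fix $y$ outside a null set. The function $\Psi=\Phi-J(y)$ is bounded, and it tends to $0$ for $z\ne0$ as $t\downarrow0$. We claim that also $\rho\Psi_t\to0$ in distributions in $z$.

The absolutely continuous part of $\Psi_t$ is $N_t\cdot X_z+N\cdot\partial_zY_t$, which is bounded. On compact subsets of $\{z\neq0\}$, the factors $N,N_t,X_z$ converge uniformly as $t\downarrow0$, and $\partial_zY_t$ converges weak-$*$ to $\partial_zU$. The limit is $J\,(\operatorname{div}u_0)\circ X^0=0$.

The singular part consists of masses on $\gamma_{\pm1}$ proportional to $N\cdot[Y_z]_{\pm1}$. At $t=z=0$ we have $N=\nu:=(-\nabla h_0,1)$, and $\nu\cdot[U]=\nu\cdot[b]=0$ by hypothesis. Taking the scalar product of (4.3) with $\nu$ at $t=0$ gives

$$\nu\cdot Y_z(0+,y,0)=\nu\cdot b(y,0\pm).$$

So both masses tend to $0$, which proves the claim.

The extension of $\Psi$ by zero to $t<0$ therefore solves $\Box\Psi=0$ on $\mathbb R^2$. By (U), $\Phi=J$. In particular $\operatorname{div}u=0$, by Section 2.

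**Step 3: the pressure.** For a.e. $t$ and a.e. $\xi\ne0$, the function $\hat P(t,\xi,\cdot)$ lies in $L^1\cap BV$, so it tends to zero at infinity. By dominated convergence and Lemma 2,

$$P(t,y,z)\to\pm P_\infty(t)\quad\text{as }z\to\pm\infty,$$

uniformly in $y$. If $\Gamma=\mathbb R^d$, then $P_\infty=0$, and (6.1) gives the potential $q$ in (2.2).

Let $\Gamma=\mathbb T^d$ and $j\le d$. By (6.1), the $y$-average of $P_j+\partial_{y_j}Y\cdot P$ is independent of $z$. Since $\partial_{y_j}Y$ is bounded and has average zero, the limits of this average at $z=\pm\infty$ are $\pm P_{\infty,j}$. Hence the average and $P_{\infty,j}$ both vanish, and a periodic potential $q$ exists.

For the last component, (4.2) and (4.4) show that $u$ tends to $-\rho_2^{-1}\int_0^tP_\infty$ as $x_n\to+\infty$, and to $\rho_1^{-1}\int_0^tP_\infty$ as $x_n\to-\infty$. The horizontal average of $u_n$ is independent of $x_n$, so $P_{\infty,n}=0$.

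In both cases (2.1)–(2.2) hold, and $P\to0$ as $|z|\to\infty$. By Section 2 we have a global solution of (1.1).

**Step 4: properties (a)–(c).** By (5.1), $|Y_t|+|\nabla Y|\lesssim\varepsilon$. Hence the horizontal part of $X(t,\cdot,0)$ is a diffeomorphism of $\Gamma$, and the interface is a graph of slope $O(\varepsilon)$. Also $\int_0^\infty\|P(t)\|_{L^\infty}dt\le\|P\|$. This proves (a).

Since $\lambda>0$, the $A\mathcal C$ bound controls $s+1$ further $y$-derivatives of $\nabla_yY$, uniformly in time. This gives the regularity of $h$. The functions $\nabla\Lambda^\pm$, $P$ and $Y_{tt}=(Y_{zz}-P)/\rho$ are bounded in each sector, and $Y_t,Y_z$ are continuous across $\gamma_0$. This gives the Lipschitz bounds on the three regions.

Suppose the data are continuous and $[P]_{\pm1}=0$. Then $Y\in C^1$ by Lemma 3, so $\mu$ and $\omega$ have no mass on $\gamma_{\pm1}$. It follows that $[\mathcal T(P)]_{\pm1}=0$. The fixed point therefore lies in this closed subspace, and (b) is proved.

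The integral bound in (c) is part of (5.1). For the local decay, put

$$\Pi(\tau,R)=\sup_{y,\ |\zeta|\ge R}|P(\tau,y,z)| .$$

It is dominated by an integrable function of $\tau$, and it tends to $0$ as $R\to\infty$ by Step 3. By (4.2), the incoming waves at time $t$ are bounded by

$$C\sup_{y,\ |\zeta|\ge t}|G|+C\int_0^t\Pi(\tau,t-\tau)\,d\tau,$$

which tends to $0$. By (4.3) and (4.4), the outgoing waves then tend to $0$ uniformly for bounded $z$. This proves (c).

**Step 5: uniqueness.** The uniqueness class consists of the solutions $(\tilde Y,\tilde P)$ of (2.1)–(2.2) such that:

- $\tilde Y$ is locally Lipschitz;
- $\tilde P\to0$ as $|z|\to\infty$;
- $\mathbf 1_{t<T}\tilde P\in A\mathcal P$ for every finite $T$, with $\lambda=1$ and $s=0$.

For such a solution, Lemma 6 and the uniqueness statements in Lemmas 2–4 give

$$\mathbf 1_{t<T}\tilde P=\mathbf 1_{t<T}\,\mathcal T(\mathbf 1_{t<T}\tilde P).$$

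Now use the norms with $\lambda=0$. They are all integrals in time, so $T\mapsto\|\mathbf 1_{t<T}\tilde P\|$ is continuous and starts from $0$. By Step 1, whenever this quantity is at most $R_0$ it is at most $R_0/2$. It therefore never exceeds $R_0/2$. The contraction estimate gives

$$\|\mathbf 1_{t<T}(P-\tilde P)\|\le\tfrac12\|\mathbf 1_{t<T}(P-\tilde P)\| .$$

Hence $\tilde P=P$ and $\tilde Y=Y$. ∎

## 7. Proof of Theorem 2

Take $s=0$, and choose $\lambda>0$ with $\int\ell\,|\widehat{\nabla h_0}|\,d\xi\le2\varepsilon_h$. Constants may now depend on $V$.

**Construction of the data.** Here $X^0=(y,z+h_0(y))$. Regard $\nabla h_0$ as an $n$-vector with last component $0$. The differential conditions in (1.3) become

$$
\operatorname{div}U=\nabla h_0\cdot\partial_zU,\qquad
\operatorname{curl}(\rho U)=-\operatorname{curl}\big(\rho(V+U_n)\nabla h_0\big). \tag{7.1}
$$

No second derivatives of $h_0$ occur on the right.

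For a measure $g=g^{\rm ac}+g^0\delta_0$ on the line, put $\|g\|_*=\ell\,|g|(\mathbb R)+\lambda\|g^{\rm ac}\|_{L^\infty}$. The kernel bounds in Lemma 2 give $\|K_j*g\|_{\mathcal D}\lesssim\|g\|_*$. Also $\|Df\|_*\lesssim\|f\|_{\mathcal D}$, and multiplication by $\rho^{\pm1}$ is bounded on $\mathcal D$.

When $\omega$ is the curl of a bounded field, the system $\operatorname{div}U=\mu$, $\operatorname{curl}(\rho U)=\omega$ is solved by

$$\rho U=\mathcal H(\rho\mu^{\rm ac},\omega)+\sigma K,$$

with the number $\sigma$ chosen so that $[U_n]=\mu^0$. There is exactly one such choice, because $[K_n/\rho]=\frac12(\rho_1^{-1}+\rho_2^{-1})$. For $\xi\ne0$, Lemma 2 shows that this is the only bounded solution. It satisfies $\|U\|_{\mathcal D}\lesssim\|(\mu,\omega)\|_*$.

The terms on the right of (7.1) that contain $U$ thus define an operator of norm $O(\varepsilon_h)$ on $A\mathcal D$. A Neumann series gives a solution

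$$U=U^\flat+O(\varepsilon_h^2)\quad\text{in }A\mathcal D,$$

where $U^\flat$ solves (7.1) with those terms omitted. Direct substitution shows that

$$
\hat U^\flat=v_0\,e^{-k|z|}\big(-i(\operatorname{sgn}z)\,\xi/k,\ 1\big),\qquad v_0=V\,\frac{\rho_2-\rho_1}{\rho_2+\rho_1}\,k\,\hat h_0 .
$$

On the torus, $\rho U$ has opposite limits at $z=\pm\infty$. The two averaging arguments of Step 3 show that these limits vanish and that the potential in (1.3) is periodic. Thus (1.3) holds, $\varepsilon_\lambda\lesssim\varepsilon_h$, and Theorem 1 applies.

**The final amplitude.** Let $\eta^\flat$ be the solution given by Lemma 4 with $f=0$ and data $(\hat h_0,\hat U^\flat_n)$. Let $v^\flat,m^\flat$ be its traces.

The difference $\hat Y_n-\eta^\flat$ is the solution given by Lemma 4 with $f=\mathcal H(\mu(P),\omega(P))_n$ and data $(0,\hat U_n-\hat U_n^\flat)$. After integration in $\xi$, the force and the data both have norm $O(\varepsilon_h^2)$. By Lemmas 3 and 4,

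$$\iint_0^\infty k\,\big|\partial_t\hat Y_n(t,\xi,0)-v^\flat(t,\xi)\big|\,dt\,d\xi\lesssim\varepsilon_h^2. \tag{7.2}$$

For $\eta^\flat$ we have $\alpha_j^0=r_jv_0e^{-kt/r_j}$ and $\kappa=k$. Hence $g_1=g_2=0$ and $(v^\flat,m^\flat)(0)=(v_0,0)$. For $k>0$ the traces decay exponentially. Add the two equations in (4.6) and integrate over $t>0$:

$$-2\rho_*v_0+k(r_1+r_2)\int_0^\infty v^\flat\,dt=0 .$$

Therefore

$$\int_0^\infty v^\flat\,dt=V\,\frac{\rho_2-\rho_1}{r_1+r_2}\,\hat h_0=V(r_2-r_1)\,\hat h_0 .$$

Since $X_n(t,y,0)=Y_n(t,y,0)$ equals $h_0(y)$ at $t=0$, this identity and (7.2) prove the theorem. ∎

## 8. A pointwise condition on the data

Let $j=\lfloor d/2\rfloor+3$. Suppose that $h_0$ is $C^j$ and that $u_0,B_0$ are $C^j$ up to the interface on each side. Suppose that, for $|\alpha|\le j$,

$$
|\partial^\alpha h_0|\le\delta\,(1+|x'|)^{-n},\qquad |\partial^\alpha(u_0,B_0-\bar B)|\le\delta\,(1+|x|)^{-n}.
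$$

On the torus, replace $x'$ by $0$ in the weights. If $\delta$ is small, then $\varepsilon\lesssim\delta$ and (1.2) holds with $s=0$.

Indeed, along a field line $|X^0_n|\ge|z|/2-\delta$, so the weight is integrable in $z$. Differentiating the field-line equation and using Grönwall's inequality shows that $Y^0$ and its derivatives of order at most $j$ are $O(\delta)$ on each side. Hence $|\partial^\alpha G|\lesssim\delta(1+|y|+|z|)^{-n}$ for $|\alpha|\le j$, with the same convention on the torus. Since $n-d/2>1$,

$$\int\|\nabla^iG(\cdot,z)\|_{H^{j-2}(\Gamma)}\,dz\lesssim\delta\qquad(i=0,1,2).$$

The claim follows from $\int|\hat f|\,d\xi\lesssim\|f\|_{H^{j-2}}$, applied also to $\nabla h_0$ and $\nabla^2h_0$, and from $\|f\|_{L^\infty}\le\|f'\|_{L^1}$ for integrable $f$ on a half-line.
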